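\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,geometry,hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbA}{\mathbb{A}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fZ}{\mathfrak{Z}}
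\newcommand{\sD}{\mathsf{D}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\Frob}{\mathrm{Frob}}
\newcommand{\Bun}{\mathrm{Bun}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}

\title{On the integral cohomology of simple Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the Galois action on the \'etale cohomology of Kottwitz's simple Shimura varieties with integral and torsion coefficients, for every prime $\ell$, every level and every degree. The action satisfies the Cayley--Hamilton identity of a Hecke-valued determinant interpolating $r_{-\mu}\circ\varphi_\pi$, without passing to a quotient by a nilpotent ideal. At primes of bad reduction we express this determinant through the integral Bernstein center. At a non-Eisenstein maximal ideal, the cohomology is the tensor product of the expected Galois representation with a multiplicity module. Inverting $\ell$ and taking Euler characteristics gives a stronger form of the theorem of Chi and Haines.
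\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
This paper concerns the Galois action on the cohomology of the simple Shimura varieties of \cite{Kot92} when the coefficients are integral or torsion. With rational coefficients, the alternating sum of the cohomology was computed by Kottwitz at primes of good reduction, and by Scholze--Shin \cite{SS13}, Shen \cite{She18} and Chi--Haines \cite{CH25} at many primes of bad reduction. We have two aims. The first is to prove a form of these results that holds in each degree, for the global Galois group, and before inverting $\ell$. The second is to split off the Galois representation as a tensor factor of the integral cohomology.

\subsection{Main results}
Let $F$ be a CM field, $F_0$ its maximal totally real subfield, and $D$ a central division algebra of dimension $n^2$ over $F$ with an involution of the second kind. Let $G$ be the unitary similitude group, and $\Sh_K$ the projective Shimura varieties attached to it in \cite{Kot92}. Write $d$ for their dimension, $E$ for the reflex field and $\Gamma_E$ for its absolute Galois group. Let $r=r_{-\mu}$ be the representation of $\hat G\rtimes\Gamma_E$ defined by the Shimura datum, and $N$ its dimension.

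Let $\fp$ be a prime of $E$ above $p\neq\ell$, and suppose that all places of $F_0$ above $p$ split in $F$. The main theorem of \cite{CH25} states that, for an algebraic representation $\xi$ of $G$,
\begin{equation}\label{eq:CH}
\sum_i(-1)^iH^i_\xi=\sum_{\pi_f}a(\pi_f)\,\pi_f\otimes(r\circ\varphi_{\pi_p}|_{W_{E_\fp}})|\cdot|^{-d/2}.
\end{equation}
Here $H^i_\xi$ is the $\Ql$-cohomology of the tower, $a(\pi_f)$ is Kottwitz's integer, and $\varphi_{\pi_p}$ is the semisimple $L$-parameter. The identity holds in the Grothendieck group of $G(\bbA_f^p)\times\mathcal G(\Z_p)\times W_{E_\fp}$, where $\mathcal G(\Z_p)$ is a parahoric subgroup. Torsion classes leave no trace in it.

Let $\ell$ be any prime and $\cO$ the ring of integers of a large enough finite extension of $\Q_\ell$. Fix a neat level $K=\prod K_q$ and a finite set $S\ni\ell$ of bad primes, as in \S\ref{sec:notation}. Let $\cV$ be an $\cO$-module with a continuous action of $K_\ell$, either finite or free of finite rank. Let $\T$ be the image of the spherical Hecke algebra away from $S$ in
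\[\End_{D(\cO)}\big(R\Gamma(\Sh_K,\cV)\big).\]
For any $\fp\nmid\ell$ and $\gamma\in W_{E_\fp}$ there is a polynomial $\sH_\gamma(X)$, with coefficients in the Bernstein center of $G(\Q_p)$ over $\cO$, whose value on an irreducible $\Ql$-representation $\pi_p$ is
\[\det\big(X-r(\varphi_{\pi_p}(\gamma))\,|\gamma|^{-d/2}\big).\]
In general $\varphi_{\pi_p}$ means the Fargues--Scholze parameter. For $p$ as in \eqref{eq:CH} it is the usual one \cite{HKW22}.

We use determinants in the sense of Chenevier \cite{Che14}. A determinant $\sD:\T[\Gamma_E]\to\T$ assigns a characteristic polynomial $\sD(X-y)$ to each element $y$ of the group algebra.

\begin{thm}\label{thm:main}
There is a unique continuous determinant $\sD:\T[\Gamma_E]\to\T$ of dimension $N$ that satisfies \textup{(1)} below. It also satisfies \textup{(2)} and \textup{(3)}.
\begin{enumerate}
\item For each $m$, we have $\sD(X-\Frob_\fq)\equiv\sH_{\Frob_\fq}(X)\bmod\ell^m$ for almost all primes $\fq$ of $E$.
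\item Let $\fp\nmid\ell$ be any prime of $E$, and let $\gamma\in W_{E_\fp}$ stabilize some CM type of $F$. Then the coefficients of $\sD(X-\gamma)$ and those of $\sH_\gamma(X)$ define the same endomorphisms of $R\Gamma(\Sh_K,\cV)$.
\item For every $y\in\T[\Gamma_E]$, the endomorphism $y$ of $R\Gamma(\Sh_K,\cV)$ is annihilated by the polynomial $\sD(X-y)$.
\end{enumerate}
\end{thm}

The condition in (2) holds for all $\gamma\in W_{E_\fp}$ in each of the following cases:
\begin{itemize}
\item[(i)] all places of $F_0$ above $p$ split in $F$, as in \cite{CH25};
\item[(ii)] $p\ne\ell$ is arbitrary and no signature of $G$ equals $(n/2,n/2)$, for instance if $n$ is odd.
\end{itemize}

\begin{cor}\label{cor:main}
\begin{enumerate}
\item In cases \textup{(i)} and \textup{(ii)}, the identity \eqref{eq:CH} holds in the Grothendieck group of $G(\bbA_f)\times W_{E_\fp}$.
\item Let $\fm$ be a system of Hecke eigenvalues in $H^*(\Sh_K,\overline\bbF_\ell)$, and let $\bar R_\fm$ be the semisimple representation of $\Gamma_E$ with determinant $\sD\bmod\fm$. For every $i$, each Jordan--H\"older factor of the $\Gamma_E$-module $H^i(\Sh_K,\overline\bbF_\ell)_\fm$ occurs in $\bar R_\fm$.
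\end{enumerate}
\end{cor}

In case (i), part (1) is the strengthening of \eqref{eq:CH} that Chi and Haines expected. Emerton and Gee point out in the introduction of \cite{EG15} that a statement like (2) did not seem to be known for $U(2,1)$.

Our second theorem reflects the shape of $r$. Fix a CM type $\Phi$ and let $\Gamma_\Phi$ be its stabilizer in $\Gamma_E$. It contains $\Gamma_{\tilde F}$, where $\tilde F$ is the Galois closure of $F$. We have
\[\hat G=\GL_n^\Phi\times\mathbb G_m,\qquad r=\omega\otimes\bigotimes_{\tau\in\Phi}\Lambda^{a_\tau},\]
where $\omega$ is the projection to $\mathbb G_m$ and $(a_\tau,n-a_\tau)$ is the signature at $\tau$. A representation $\rho$ of $\Gamma_F$ gives representations $\rho^\tau$ of the groups $\Gamma_{\tau F}$. By tensor induction it gives a representation $\bigotimes_\tau\Lambda^{a_\tau}\rho^\tau$ of $\Gamma_\Phi$.

In \S\ref{sec:det} we construct an $n$-dimensional determinant $\sD_0:\T[\Gamma_F]\to\T$ interpolating the Satake parameters of the unitary group, and a character $\chi:\Gamma_\Phi\to\T^\times$ coming from the central character. A maximal ideal $\fm\subset\T$ is \emph{non-Eisenstein} if $\sD_0\bmod\fm$ is absolutely irreducible. In that case $\sD_0$ comes from a representation $\rho_\fm:\Gamma_F\to\GL_n(\T_\fm)$.

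\begin{thm}\label{thm:tensor}
\begin{enumerate}
\item The groups $\Gamma_{\tau F}$, $\tau\in\Phi$, have pairwise commuting continuous actions $\theta_\tau$ on $H^i(\Sh_K,\cV)$ such that each $g\in\Gamma_{\tilde F}$ acts as $\chi(g)\prod_\tau\theta_\tau(g)$. The action $\theta_\tau$ commutes with the Hecke operators away from $\ell$ and satisfies the Cayley--Hamilton identity of $\Lambda^{a_\tau}\sD_0^\tau$.
\item Let $\fm$ be non-Eisenstein. There are a finite commutative $\T_\fm$-algebra $\T^+$, a continuous representation $R_\fm:\Gamma_E\to\GL_N(\T^+)$ with determinant $\sD$, and $\T^+$-modules $M^i$ with trivial Galois action, such that for all $i$
\[H^i(\Sh_K,\cV)_\fm\cong R_\fm\otimes_{\T^+}M^i,\qquad R_\fm|_{\Gamma_\Phi}=\chi\otimes\bigotimes_{\tau\in\Phi}\Lambda^{a_\tau}\rho_\fm^\tau.\]
The Hecke operators away from $\ell$ act through $M^i$. If $\Gamma_\Phi=\Gamma_E$, which can be arranged in case \textup{(ii)}, one can take $\T^+=\T_\fm$.
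\end{enumerate}
\end{thm}

We do not assume that $R_\fm$ is residually irreducible, or that $\fm$ is generic in the sense of Caraiani--Scholze \cite{CS17}.

For a Frobenius element $y$, Theorem \ref{thm:main}(3) is essentially the Eichler--Shimura relation \cite{Wed00}. With torsion coefficients this relation is proved by Daniels, van Hoften, Kim and Zhang \cite{DvHKZ24,DvHKZ26}, who also construct partial Frobenius operators and constrain the action of each local Weil group. The new point here is that $y$ may combine Frobenius elements at different primes. For $N=2$ and irreducible residual representation, the relation for group elements already gives a tensor decomposition, by Boston--Lenstra--Ribet \cite{BLR91} and Carayol \cite{Cay94}. In higher dimension such arguments need hypotheses on the Galois image, as in \cite{EG15}, or rational coefficients, as in the work of Nekov\'a\v r \cite{Nek18} and Fayad--Nekov\'a\v r \cite{FN19}. Actions like the $\theta_\tau$ are predicted by the plectic conjecture of Nekov\'a\v r and Scholl \cite{NS16}.

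One case is left open. If some signature is $(n/2,n/2)$ and some place of $F_0$ above $p$ does not split in $F$, then $W_{E_\fp}$ may contain elements that stabilize no CM type. We do not prove Theorem \ref{thm:main}(2) for those elements.

Some of our inputs are recent preprints. In particular, Proposition \ref{prop:galois} uses \cite{DvHKZ26} and the endoscopic classification for unitary groups, whose last outstanding hypotheses are established in \cite{AGIKMS} and \cite{HD26}.

\subsection{Strategy of proof}
Each of our assertions says that some operator, built from Galois elements and Hecke operators, is zero or is integral. We show that such operators are detected in characteristic zero, in the middle degree, and on automorphic representations whose Galois image is as large as possible. For those representations the cohomology can be described by Nekov\'a\v r's method. Scholze \cite{Sch15} relates torsion Hecke eigenvalues to characteristic zero by passing through coherent cohomology. That route loses the global Galois action, so we take another.

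We add level at $2d+1$ primes $q$ that are congruent to $1$ modulo a large power of $\ell$, much as in Taylor's Ihara avoidance \cite{Tay08}. A quantitative form of Koshikawa's argument \cite{Kos21} gives an element $x_q$ of the group algebra of $G(\bbF_q)$, a bounded power of which kills the cohomology outside the middle degree. Modulo $\ell^m$, the norm element of $G(\bbF_q)$ is divisible by a high power of $x_q$. If an operator vanishes rationally, each auxiliary prime then shifts the obstruction to its integral vanishing by one degree. After $2d+1$ steps the obstruction vanishes for degree reasons. This is a finite-level relative of the acyclicity lemma of Peskine and Szpiro, as it is used in \cite{CG18}.

A limit multiplicity argument in the tower at $\ell$ next lets us discard the representations with small Galois image. Finally, the spectral action of Fargues and Scholze at the good primes gives enough integral operators to generate the full matrix algebra of $r$ at a non-Eisenstein ideal.

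\subsection{Organization of the article}
In \S\ref{sec:algebra} we prove three algebraic lemmas. In \S\ref{sec:igusa} we recall the spectral action and prove the vanishing statement at auxiliary primes. In \S\ref{sec:density} we carry out the reduction to characteristic zero. In \S\ref{sec:large} we treat representations with large image. In \S\ref{sec:proof} we prove the main results.

\subsection{Notations}\label{sec:notation}
Number fields lie in $\overline\Q$, and cohomology is taken over $\overline\Q$. Weil groups are mapped to $\Gamma_\Q$ using arbitrary embeddings $\overline\Q\to\overline\Q_p$, and Frobenius elements are geometric. For each embedding $\tau$ of $F$ we fix an extension $\tilde\tau\in\Gamma_\Q$ and put $\rho^\tau(g)=\rho(\tilde\tau^{-1}g\tilde\tau)$. We fix $\Ql\cong\mathbb C$ and follow the sign conventions of \cite{Kot92,CH25}.

We assume that $\cO[1/\ell]$ splits $G$ and that $\cO$ contains square roots of all elements of $\Z_\ell^\times$. We put $\cO_m=\cO/\ell^m$ and let $V=\bigotimes_\tau\Lambda^{a_\tau}\cO^n$ be the space of $r$. The set $S$ is so large that $\prod_{q\in S}K_q$ is neat and that, for $q\notin S$, the field $F$ is unramified at $q$ and $K_q$ is hyperspecial. For $\Sigma\supset S$ we write $\T^\Sigma$ for the abstract spherical Hecke algebra over $\cO$ away from $\Sigma$. The ring $\T^\Sigma\otimes\Ql$ is a domain. The \emph{norm element} of a finite group is the sum of its elements.

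\section{Preparations in homological algebra}\label{sec:algebra}
\subsection{A vanishing criterion for endomorphisms}
Let $\Omega_0,\dots,\Omega_s$ be finite groups. Put $\Omega=\Omega_1\times\dots\times\Omega_s$ and $A_i=\cO_m[\Omega_i]$. For $J\subset\{1,\dots,s\}$ let $\Omega^J\subset\Omega$ be the product of the factors with index outside $J$. Let $C$ be a complex of finite free $\cO_m[\Omega_0\times\Omega]$-modules in degrees $[0,s-1]$, and put
\[\cE_J=\Hom^\bullet_{\cO_m[\Omega_0\times\Omega^J]}(C,C).\]

\begin{lem}\label{lem:criterion}
Let $e$ be an endomorphism of $C$. Suppose that for $1\le i\le s$ there are $y_i\in A_i$ such that:
\begin{itemize}
\item[(a)] whenever $i\in J$, the map $f\mapsto y_ify_i$ kills $H^j(\cE_J)$ for $j<0$ and kills the class of $e$ in $H^0(\cE_J)$;
\item[(b)] the norm element $\nu_i$ of $\Omega_i$ lies in the two-sided ideal generated by $y_i^{2s}$.
\end{itemize}
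Then the endomorphism induced by $e$ on the coinvariants $C_\Omega$ is null-homotopic over $\cO_m[\Omega_0]$.
\end{lem}
\begin{proof}
Tensor products are over $\cO_m$. The complex $\cE=\Hom^\bullet_{\cO_m[\Omega_0]}(C,C)$ lies in degrees $>-s$. Its terms are free, hence injective, modules over $\cO_m[\Omega\times\Omega]$. Consider the complexes of bimodules
\[Q_i=[A_i\otimes A_i\to A_i],\qquad a\otimes b\mapsto ay_i^{2i}b,\]
in degrees $-1,0$, and put $X_k=Q_1\otimes\dots\otimes Q_k\otimes A_{k+1}\otimes\dots\otimes A_s$. There is a bimodule map $e_0:X_0\to\cE$ with $1\mapsto e$. We claim that it extends to chain maps $e_k:X_k\to\cE$.

Suppose $e_k$ is given. Let $Y$ be obtained from $X_k$ by replacing $A_{k+1}$ with $A_{k+1}\otimes A_{k+1}$, and let $u:Y\to X_k$ be multiplication. Let $\delta:Y\to Y$ be given on the new factor by $a\otimes b\mapsto ay_{k+1}\otimes y_{k+1}b$. Then $X_{k+1}$ is the cone of $u\delta^{k+1}$, so we must show that $e_ku\delta^{k+1}$ is null-homotopic.

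The term $Y^{-j}$, for $0\le j\le k$, is a sum of bimodules $P_J$ with $k+1\in J$. Here $P_J$ has the factor $A_i\otimes A_i$ for $i\in J$ and $A_i$ otherwise. We have $\Hom(P_J,\cE)=\cE_J$, on which $\delta$ acts by $f\mapsto y_{k+1}fy_{k+1}$. The restriction of $e_ku$ to the subcomplex $Y^0$ is the cocycle $e\in\cE_{\{k+1\}}$. By (a), $e_ku\delta$ therefore factors through $Y/Y^0$ up to homotopy. Its restriction to the subcomplex $Y^{-1}$ of $Y/Y^0$ is given by classes in the groups $H^{-1}(\cE_J)$, which $\delta$ kills. Repeating this for all $k+1$ terms proves the claim.

By (b), the map $\cO_m\to Q_i$, $1\mapsto\nu_i$, is zero on $H^0$. So it factors through $\tau_{\le-1}Q_i$ in the derived category of bimodules. The tensor product of these maps factors through an object of $D^{\le-s}$, and hence its composite with $e_s$ is zero in the derived category. That composite sends $1$ to $\nu e$, where $\nu$ is the norm element of $\Omega$. Since $\cE$ is a bounded complex of injectives, $\nu e$ is a coboundary in
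\[\cE^{\Omega\times\Omega}=\Hom^\bullet_{\cO_m[\Omega_0]}(C_\Omega,C^\Omega).\]
As $\nu:C_\Omega\to C^\Omega$ is an isomorphism, the lemma follows.
\end{proof}

\subsection{Norm elements}\label{sec:norm}
Let $q\equiv1\bmod\ell^2$ be a prime and $\Omega_q=\GL_n(\bbF_q)^\Phi\times\bbF_q^\times$. Write its standard Borel subgroup as $T_\ell\ltimes B'$, where $T_\ell$ is the $\ell$-part of the diagonal torus and $B'$ has order prime to $\ell$. Let $\epsilon$ be the idempotent that averages over $B'$, and let $\zeta$ generate the $\ell$-part of $\bbF_q^\times$. Put
\[\Delta=\prod_\alpha\big(\alpha^\vee(\zeta)^{n!}-1\big)\in\cO[T_\ell],\qquad x_q=\epsilon\Delta=\Delta\epsilon\in\cO[\Omega_q],\]
where $\alpha$ runs over all roots. The anti-involution $g\mapsto g^{-1}$ fixes $x_q$.

\begin{lem}\label{lem:norm}
Fix $m$ and $t$. If $q$ is $\ell$-adically close enough to $1$, then the norm element of $\Omega_q$ lies in $\cO_m[\Omega_q]x_q^t$.
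\end{lem}
\begin{proof}
It suffices to show that $\Delta^t$ divides the norm element of $T_\ell$ in $\cO_m[T_\ell]$. Choose, independently of $q$, a primitive algebraic character $\lambda$ of the diagonal torus with $\langle\lambda,\alpha^\vee\rangle\neq0$ for all $\alpha$. It maps $T_\ell$ onto $\langle\zeta\rangle$. Multiplication by the norm element of its kernel identifies $\cO_m[\langle\zeta\rangle]$ with an ideal of $\cO_m[T_\ell]$, and matches the norm elements of $\langle\zeta\rangle$ and $T_\ell$. On this ideal $\Delta^t$ acts by $f(\zeta)$, where
\[f=\prod_\alpha(Y^{n!\langle\lambda,\alpha^\vee\rangle}-1)^t.\]
The ring $\cO_m[Y^{\pm1}]/(f)$ is finite and independent of $q$. So $\zeta$ has bounded order in its quotient $\cO_m[\langle\zeta\rangle]/(f(\zeta))$. The norm element of $\langle\zeta\rangle$ vanishes in this quotient once the $\ell$-group $\langle\zeta\rangle$ is large enough.
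\end{proof}

\subsection{Ranks in uniform towers}
The next lemma is a special case of a theorem of Harris \cite{Har79}.

\begin{lem}\label{lem:rank}
Let $U$ be a uniform pro-$\ell$ group, $U_k=U^{\ell^k}$, and $0\ne\vartheta\in\cO[[U]]$. Then multiplication by $\vartheta$ on $\cO[U/U_k]$, on either side, has rank $(1-o(1))[U:U_k]$.
\end{lem}
\begin{proof}
After dividing by a power of a uniformizer, we may assume that $\vartheta$ is nonzero over the residue field $\kappa$, and bound the rank there. Let $h=\dim U$. For the filtration by powers of the augmentation ideal, the graded ring of $\kappa[[U]]$ is $\kappa[X_1,\dots,X_h]$. That of $\kappa[U/U_k]$ is its quotient by the $X_i^{\ell^k}$ \cite[Ch.~7]{DDMS}. If the symbol of $\vartheta$ has degree $t$, multiplication by it is injective on the span of the monomials with all exponents less than $\ell^k-t$. So the rank is at least $(\ell^k-t)^h$ for large $k$.
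\end{proof}

\section{Igusa stacks and auxiliary primes}\label{sec:igusa}
\subsection{The spectral action}\label{sec:FS}
For $p\neq\ell$ let $Z^1_p$ be the $\cO$-scheme of $L$-parameters of $G_{\Q_p}$, and $\fZ_p$ its ring of $\hat G$-invariant functions. The center of $G$ is a torus, so the following results of Fargues and Scholze hold for every $\ell$.
\begin{itemize}
\item[(A)] The ring $\fZ_p$ acts on the identity functor of $D_{\mathrm{lis}}(\Bun_G,\cO)$, and the action commutes with Hecke operators. On the stratum of $b\in B(G)$ it acts through the Bernstein center of $G_b(\Q_p)$ over $\cO$. On an irreducible $\Ql$-representation of $G_b(\Q_p)$ it acts by evaluation at the Fargues--Scholze parameter, twisted by an unramified character with values in the center of $\hat G_b$ \cite[Thms.~IX.0.3, IX.7.2]{FS}. The case $b=1$ defines $\sH_\gamma$.
\item[(B)] The $\fZ_p$-algebra of $\hat G$-equivariant maps $Z^1_p\to\End(V)$ acts on the Hecke operator $T_V$ by natural transformations. For $\gamma\in W_{E_\fp}$, the map $\varphi\mapsto r(\varphi(\gamma))$ gives the action of $\gamma$ on $T_V$ \cite[Thm.~X.0.1]{FS}.
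\end{itemize}
Now let $q\notin S$, let $\fq\mid q$ be a prime of $E$, and let $U^q\subset K^q$ be open. The Shimura variety with level $U^q$ and infinite level at $q$ is the fiber product over $\Bun_G$ of the flag variety $\mathrm{Fl}$ and an Igusa stack. This description is compatible with the Hecke action away from $q$ \cite[Thm.~1.3]{Zha23}, \cite[Thm.~I]{DvHKZ24}. A finite smooth $\cO[U^q]$-module $\cV$ defines a local system on the Igusa stack. Let $\cF_\cV$ be its derived pushforward to $\Bun_G$. Base change gives the following formula.
\begin{itemize}
\item[(C)] There are $G(\Q_q)\times W_{E_\fq}$-equivariant isomorphisms, natural in $\cV$ and in $U^q$,
\[\varinjlim_{U_q}R\Gamma(\Sh_{U_qU^q},\cV)\cong R\Gamma(\mathrm{Fl},\cF_\cV|_{\mathrm{Fl}})\cong i_1^*T_V\cF_\cV[-d](-d/2).\]
\end{itemize}
For constant $\cV$ this is \cite[Thm.~IV]{DvHKZ24}, written in our sign convention. The general case follows by descent from a level at which $\cV$ is constant.

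\subsection{Vanishing at auxiliary primes}
Call $q\notin S$ \emph{auxiliary} if it splits completely in $F$ and $q\equiv1\bmod\ell^2$. We then identify $K_q$ with $\GL_n(\Z_q)^\Phi\times\Z_q^\times$ and let $K_q^+$ be the kernel of $K_q\to\Omega_q$. The number $c$ of Newton strata of $\mathrm{Fl}$ does not depend on the auxiliary prime $q$.

\begin{prop}\label{prop:vanishing}
Let $q$ be auxiliary, $U^q\subset K^q$ open, and $\cV$ a finite smooth $\cO[U^q]$-module. Then $x_q^c$ kills $H^j(\Sh_{K_q^+U^q},\cV)$ for all $j\ne d$.
\end{prop}
\begin{proof}
By Poincar\'e duality we may assume $j>d$. Let $U_q\subset K_q$ be the preimage of $B'$. We must show that $\Delta^c$ kills $H^j(\Sh_{U_qU^q},\cV)$.

Let $I$ be the inertia group at $q$ and $I'$ the kernel of $I\to\Z_\ell(1)$. Since $I'$ has pro-order prime to $\ell$, the parameters trivial on $I'$ form an open and closed subscheme of $Z^1_q$. Choose $\gamma\in I$ that corresponds to $\zeta$ under local class field theory. Define $z\in\fZ_q$ to be $\prod_\alpha(\alpha(\varphi(\gamma))^{n!}-1)$ on this subscheme and $0$ elsewhere. Here $\alpha$ runs over the roots of $\hat G$, so that the product is an invariant function of $\varphi(\gamma)$.

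If an irreducible $\Ql$-representation has a nonzero $U_q$-fixed vector on which $T_\ell$ acts by $\psi$, it is a subquotient of a principal series of inertial type $\psi$. So $z$ acts on it by $\psi(\Delta)$. Thus $z$ and $\Delta$ agree on the $U_q$-invariants of all irreducible $\Ql$-representations. They are therefore equal in the Hecke algebra of $U_q$ over $\cO$.

Let $b$ be a non-ordinary Newton stratum. We claim that $z$ acts by zero on the stratum $b$ of $\Bun_G$. Some slope of $b$ is not an integer, so $G_b$ has a factor $\GL_k(D')$ with $D'$ a noncommutative division algebra. By (A) and \cite[Thm.~1.0.3]{HKW22}, the parameter $\varphi$ of an irreducible representation of $G_b(\Q_q)$ has a $\GL_n$-component containing one of the following:
\begin{itemize}
\item two characters with ratio $|\cdot|$;
\item an irreducible summand of dimension $h$, with $1<h\le n$.
\end{itemize}
Suppose that $\varphi$ is trivial on $I'$. In the first case $\varphi(\gamma)$ has a repeated eigenvalue. In the second it has eigenvalues $\eta\ne\eta^q$, where $\eta$ has $\ell$-power order and $\eta^{q^h-1}=1$. As $q\equiv1\bmod\ell^2$, the integers $q^h-1$ and $h(q-1)$ have the same $\ell$-adic valuation, so $(\eta^q/\eta)^{n!}=1$. In all cases $z(\varphi)=0$. The Bernstein center over $\cO$ embeds in the Bernstein center over $\Ql$, so the claim follows.

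Filter the restriction of $\cF_\cV$ to the image of $\mathrm{Fl}$ by its $c$ strata, and apply (C). Since $z$ commutes with $T_V$, it kills every graded piece of $R\Gamma(\Sh_{U_qU^q},\cV)$ except possibly the ordinary one.

The ordinary piece is the cohomology of the preimage of the closed ordinary stratum of $\mathrm{Fl}$, taken at level $U_qU^q$. By \cite[\S4]{CS17}, this preimage has the same rank one points as the locus $Y$ of ordinary reduction. So it is the closure of $Y$, and it has the same cohomology with coefficients in $\cV$. At hyperspecial level the integral model is projective, and its ordinary locus is the nonvanishing locus of the Hasse invariant, a section of an ample line bundle. Hence $Y$ is finite over an affinoid, and so is affinoid. By Artin vanishing \cite[Thm.~1.3]{Han20}, its cohomology vanishes in degrees $>d$. Therefore $z^c$ kills $H^j$ for $j>d$.
\end{proof}

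By passage to the limit, the proposition also holds when $\cV$ is free of finite rank over $\cO$.

\section{Reduction to characteristic zero}\label{sec:density}
\subsection{The ring of operators}
Fix an infinite set $\cQ$ of auxiliary primes that has density zero and converges $\ell$-adically to $1$. Call an open normal subgroup $K'=\prod K'_q$ of $K$ \emph{admissible} if $K'_q=K_q$ for $q\notin\cQ\cup\{\ell\}$. If $Q\subset\cQ$ is a finite set at which $K'$ agrees with $K$, let $K'(Q)$ be obtained by replacing $K_q$ with $K_q^+$ for $q\in Q$.

The group $K/K'$ acts freely on $\Sh_{K'}$. A triangulation shows that, for $\cV$ free over $\cO$, the complex $R\Gamma(\Sh_{K'},\cV)$ is represented by finite free $\cO[K/K']$-modules in degrees $[0,2d]$. One recovers a lower level by taking invariants, or equivalently coinvariants. We can thus form the profinite ring
\[\cB=\varprojlim_{K',m}\End_{D(\cO_m[K/K'])}\big(R\Gamma(\Sh_{K'},\cO_m)\big).\]
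For every $\cV$ as in the introduction, $\cB$ acts continuously and $K/K'$-equivariantly on $R\Gamma(\Sh_{K'},\cV)$. For finite $\cV$, one tensors with $\cV$ at a deep level and takes invariants. For free $\cV$, one passes to the limit. The action commutes with pullback and trace between admissible levels. Elements of $\Gamma_E$, and Hecke operators of level $K$ at primes outside $\cQ\cup\{\ell\}$, define elements of $\cB$.

\subsection{Adding auxiliary level}
\begin{prop}\label{prop:level}
Let $\cV$ be free over $\cO$, let $K'$ be admissible, and let $m\geq1$. Let $Q\subset\cQ$ consist of $2d+1$ sufficiently large primes. Let $e$ be an endomorphism of $R\Gamma(\Sh_{K'(Q)},\cV)$ in $D(\cO[K/K'(Q)])$ such that
\[x_q^c\,e\,x_q^c=0\quad\text{on }H^d(\Sh_{K'(Q)},\cV)[1/\ell]\quad\text{for all }q\in Q.\]
Then $e$ induces zero on $R\Gamma(\Sh_{K'},\cV/\ell^m)$ in $D(\cO_m[K/K'])$.
\end{prop}
\begin{proof}
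We have $K/K'(Q)=\Omega_0\times\prod_{q\in Q}\Omega_q$, where $\Omega_0=K/K'$. Let $C$ be a free complex in degrees $[0,2d]$ representing $R\Gamma(\Sh_{K'(Q)},\cV)$. Fix $q\in J\subset Q$. Put $B=\cO[\Omega_0\times\Omega^J]$ and $\cE_J=\Hom^\bullet_B(C,C)$, and let $\delta(f)=x_q^cfx_q^c$.

For a finite $B$-module $M$, the complex $\Hom_B(C,M)$ is Pontryagin dual to
\[M^\vee\otimes_BC=R\Gamma(\Sh_{K(J)},M^\vee\otimes\cV).\]
By Proposition \ref{prop:vanishing}, precomposition with $x_q^c$ kills $H^i(\Hom_B(C,M))$ for $i\neq-d$. By the same proposition, $x_q^c$ kills $H^j(C/\ell^k)$ for $j\ne d$ and any $k$. Hence $\delta$ kills all terms with $(i,j)\neq(-d,d)$ in the spectral sequence
\[H^i\big(\Hom_B(C,H^j(C/\ell^k))\big)\Rightarrow H^{i+j}(\cE_J/\ell^k).\]
So $\delta^{2d+1}$ kills $H^j(\cE_J/\ell^k)$ for all $j\neq0$.

The endomorphism $\delta(e)$ is zero on all of $H^*(C)[1/\ell]$, and $B[1/\ell]$ is semisimple. Thus $\delta(e)$ is a torsion class in $H^0(\cE_J)$, and so it comes from $H^{-1}(\cE_J/\ell^k)$ for some $k$. It follows that $\delta^{2d+2}(e)=0$ in $H^0(\cE_J)$.

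Now apply Lemma \ref{lem:criterion} to $C/\ell^m$, with $s=2d+1$ and $y_q=x_q^{(2d+2)c}$. We have checked (a). Lemma \ref{lem:norm} gives (b), because the exponent does not depend on $q$.
\end{proof}

\begin{rem}
Take $K'=K$ and let $e$ run over the annihilator of $H^d(\Sh_{K(Q)},\cV)[1/\ell]$ in $\cO[\Gamma_E]$. We find that each Galois module $H^i(\Sh_K,\cV/\ell^m)$ is a subquotient of a finite sum of copies of $H^d(\Sh_{K(Q)},\cV)[1/\ell]$. The weight and the level at $\ell$ are unchanged, so this also gives information at the primes above $\ell$.
\end{rem}

\subsection{The density theorem}
Let $\xi_0$ be the irreducible representation of $G^{\mathrm{ad}}$ whose highest weight is $\ell$ times the sum of the positive roots. Its dimension is a power of $2\ell+1$, hence prime to $\ell$. Fix a $K_\ell$-stable lattice $\cL$ in it. The weight is regular, so the rational cohomology of $\cL$ is concentrated in degree $d$. Put
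\[\cH(K')=H^d(\Sh_{K'},\cL)\otimes_\cO\Ql=\bigoplus_{\pi_f}\pi_f^{K'}\otimes W_\pi.\]
The representations $\pi_f$ that occur are unitary, with central character of finite order.

\begin{lem}\label{lem:limit}
Let $K_0$ be admissible and equal to $K$ outside a finite set $\Sigma\supset S$. Suppose that its component $U$ at $\ell$ is uniform, and let $K_k$ be obtained by replacing $U$ with $U_k$. If $0\neq P\in\T^\Sigma\otimes\Ql$, then the kernel of $P$ on $\cH(K_k)$ has dimension $o([U:U_k])$.
\end{lem}
\begin{proof}
This is the usual limit multiplicity argument of DeGeorge and Wallach. Let $g\in G(\bbA_f^\Sigma)$ lie outside $K^\Sigma$. For large $k$ its Hecke correspondence has no fixed point on $\Sh_{K_k}(\mathbb C)$. Otherwise, by compactness, some point of the Shimura variety at infinite level would be fixed by an element of $\bigcap_kK_kgK_k$. That element would be conjugate to an element of $G(\Q)$ and have trivial component at $\ell$. It would thus be $1$, which is impossible.

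By the Lefschetz formula, each $f\in\T^\Sigma\otimes\mathbb C$ therefore has trace $f(1)\dim\cH(K_k)$ on $\cH(K_k)$ for large $k$. Apply this to the powers of the self-adjoint operator $P^*P$. Its normalized eigenvalue distributions have uniformly bounded support, so they converge weakly to the image of the spherical Plancherel measure under $|P|^2$. The Plancherel measure is absolutely continuous on the compact torus of tempered parameters, so this image has no atom at $0$. Hence $\dim\ker P=o(\dim\cH(K_k))$. Finally, Euler characteristics give $\dim\cH(K_k)=[U:U_k]\dim\cH(K_0)$.
\end{proof}

\begin{thm}\label{thm:density}
Let $e\in\cB$. Suppose that for each finite $Q\subset\cQ$ there is a nonzero $P\in\T^{S\cup Q}\otimes\Ql$ such that $Pe=0$ on $\cH(K')$ for all admissible $K'$ that agree with $K$ outside $Q\cup\{\ell\}$. Then $e=0$.
\end{thm}
\begin{proof}
Fix $m$ and an admissible $K'$ such that $U=K'_\ell$ is uniform and acts trivially on $\cL/\ell^m$. Such pairs are cofinal. Choose $Q$ as in Proposition \ref{prop:level} for $\cV=\cL$. Put $K_0=K'(Q)$ and define $K_k$ as in Lemma \ref{lem:limit}. We claim that $x_q^cex_q^c=0$ on $\cH(K_0)$ for $q\in Q$.

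Suppose not. Since $x_q$ is self-adjoint for the Poincar\'e pairing, there are
\[u_0\in x_q^cH^d(\Sh_{K_0},\cL),\qquad w_0\in x_q^cH^d(\Sh_{K_0},\cL^\vee),\qquad\text{with }\langle eu_0,w_0\rangle\neq0.\]
The cokernel of the trace from level $K_k$ to level $K_0$ embeds in $H^{d+1}(\Sh_{K_0},\cL\otimes I_k)$, where $I_k$ is the augmentation ideal of $\cO[U/U_k]$. This group is killed by $x_q^c$. So $u_0$ is a trace from every level, and by compactness it extends to a trace-compatible system $u_k\in H^d(\Sh_{K_k},\cL)$. In the same way we get a system $w_k$. By the projection formula, the elements
\[\vartheta_k=\sum_{g\in U/U_k}\langle eu_k,gw_k\rangle\,g\]
define an element $\vartheta\in\cO[[U]]$ with nonzero augmentation. As $e$ commutes with $U$, the matrix $(\langle ehu_k,gw_k\rangle)_{h,g}$ is that of right multiplication by $\vartheta_k$. By Lemma \ref{lem:rank}, the rank of $e$ on $\cH(K_k)$ is at least $(1-o(1))[U:U_k]$. But the image of $e$ lies in the kernel of a fixed nonzero $P$. This contradicts Lemma \ref{lem:limit} and proves the claim.

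By Proposition \ref{prop:level}, $e\otimes1$ is zero on
\[R\Gamma(\Sh_{K'},\cL/\ell^m)=R\Gamma(\Sh_{K'},\cO_m)\otimes\cL\]
in $D(\cO_m[K/K'])$. The rank of $\cL$ is prime to $\ell$, so the trivial representation is a direct summand of $\cL\otimes\cL^\vee$. Tensoring with $\cL^\vee$ shows that $e$ is zero on $R\Gamma(\Sh_{K'},\cO_m)$.
\end{proof}

\section{Automorphic representations with large image}\label{sec:large}
In this section $\pi$ is an automorphic representation of $G(\bbA)$ that is cohomological for $\xi_0$.

\subsection{Galois representations}
For a place $w\mid p$ of $F$, let $\varphi_{\pi,w}$ be the $n$-dimensional representation of $W_{F_w}$ obtained from $\varphi_{\pi_p}$ by standard base change. The next proposition assembles known results.

\begin{prop}\label{prop:galois}
There is a continuous irreducible representation $\rho_\pi:\Gamma_F\to\GL_n(\Ql)$, unramified almost everywhere, such that for all finite places $w\nmid\ell$
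\[(\rho_\pi|_{W_{F_w}})^{\mathrm{ss}}\cong\varphi_{\pi,w}|\cdot|^{(1-n)/2}.\]
\end{prop}
\begin{proof}
Let $G_0$ be the unitary group of $D$ over $F_0$. Restriction of automorphic forms gives an automorphic representation $\sigma$ of $G_0$ whose local components are constituents of the restrictions of those of $\pi$. We use the classification of \cite{Mok15,KMSW}, which is unconditional by \cite{AGIKMS,HD26}.

By \cite[\S3.3]{KMSW}, $\sigma$ has a global Arthur parameter. Its $\mathrm{SL}_2$ acts trivially, because no two entries of the infinitesimal character of $\xi_0$ differ by $1$. So the parameter is a regular algebraic isobaric sum $\Pi$ of conjugate self-dual cuspidal representations. By \cite{Car12,Car14} and the works cited there, $\Pi$ is tempered. Moreover it has a semisimple Galois representation $\rho_\pi$ whose Frobenius-semisimple Weil--Deligne representation at every finite $w$, including $w\mid\ell$, corresponds to $\Pi_w|\cdot|^{(1-n)/2}$.

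The group $G_0$ is anisotropic. The stabilized trace formula and \cite[Thm.~5.1.2]{Mok15} express the character of the $\Pi$-part of its automorphic spectrum as a linear combination of products of endoscopic transfers of local stable characters. By \cite[Thm.~1.6.1]{KMSW}, the factor at $v$ is a combination of characters of members of the $L$-packet attached to $\Pi_v$. It is zero if $\Pi_v$ is not relevant for $G_0(F_{0,v})$. By linear independence of characters, $\Pi_v$ is relevant and $\sigma_v$ lies in its packet.

The semisimplified parameter of $\sigma_v$ is its Fargues--Scholze parameter, by \cite[Thm.~1.0.3]{HKW22} at split places and by \cite[\S1.3]{DvHKZ26} at the others. Fargues--Scholze parameters are compatible with restriction from $G$ to $G_0$ \cite[Thm.~I.9.6]{FS}. This gives the displayed formula.

At a split place $w$, relevance means that the index of $D_w$ divides the dimension of every indecomposable summand of the Weil--Deligne representation. At the other places $D_w$ is split. So every local index divides the dimension of every direct summand of $\rho_\pi$. The least common multiple of the local indices is $n$, because $D$ is a division algebra. Hence $\rho_\pi$ is irreducible.
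\end{proof}

The group $\Gamma_\Phi$ acts on $\hat G$ by permuting the factors $\GL_n$. The character $\omega$ is dual to a central cocharacter of $G$ fixed by $\Gamma_\Phi$. Through this cocharacter, the central character of $\pi$ gives a finite order character of $\Gamma_\Phi$ by class field theory. Let $\chi_\pi$ be its product with the cyclotomic character raised to the power $\sum_\tau a_\tau(a_\tau-1)/2$, and put
\[R_{\pi,\Phi}=\chi_\pi\otimes\bigotimes_{\tau\in\Phi}\Lambda^{a_\tau}\rho_\pi^\tau:\ \Gamma_\Phi\to\GL(V\otimes\Ql).\]
We have $d=\sum_\tau a_\tau(n-a_\tau)$, and Fargues--Scholze parameters are compatible with central characters. So Proposition \ref{prop:galois} gives
\begin{equation}\label{eq:local}
\det(X-R_{\pi,\Phi}(\gamma))=\sH_\gamma(X)(\pi_p)\qquad\text{for }\fp\nmid\ell,\ \gamma\in W_{E_\fp}\cap\Gamma_\Phi.
\end{equation}
The same construction applies to every CM type.

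\subsection{Large image}
Say that $\pi$ has \emph{large image} if $(\rho_\pi^\tau)_{\tau\in\Phi}$ maps $\Gamma_{\tilde F}$ onto a Zariski dense subgroup of $\PGL_n^\Phi$.

\begin{lem}\label{lem:large}
For each finite $\Sigma\supset S$ there is a nonzero $P\in\T^\Sigma\otimes\Ql$ such that every $\pi$ that is spherical outside $\Sigma$ and satisfies $P(\pi)\neq0$ has large image.
\end{lem}
\begin{proof}
We may assume $n\geq2$. We give finitely many proper closed conditions on Satake parameters, one of which holds whenever $\pi$ does not have large image. A product of equations for them is the required $P$.

Suppose that $\rho_\pi$ is induced from a proper extension $F'/F$. Inertia groups outside $\Sigma$ act unipotently, so $F'$ is unramified outside $\Sigma$. Since $[F':F]\le n$, there are finitely many such fields. For each of them, the Chebotarev theorem gives a place $w$ of degree one outside $\Sigma$ whose Frobenius fixes no point of $\Gamma_F/\Gamma_{F'}$. Then $\tr\rho_\pi(\Frob_w)=0$.

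Suppose that $\rho_\pi$ is not induced, and let $\mathbf H\subset\PGL_n$ be the Zariski closure of its image. By Clifford theory, $\Ql^n=V_1\otimes V_2$, where $\mathbf H^\circ$ is a semisimple irreducible subgroup of $\PGL(V_1)$ and $\mathbf H$ has finite primitive image in $\PGL(V_2)$. The order of that image is bounded in terms of $n$, by Jordan's theorem. There are finitely many possibilities for $\mathbf H^\circ$ up to conjugacy, and $\mathbf H/\mathbf H^\circ$ embeds in $\mathrm{Out}(\mathbf H^\circ)\times\PGL(V_2)$. So $[\mathbf H:\mathbf H^\circ]$ is bounded. If $\mathbf H\neq\PGL_n$, then $\mathbf H^\circ$ has rank less than $n-1$. A fixed power of the Satake parameter at a fixed split place is then conjugate into one of finitely many tori of rank less than $n-1$ in $\PGL_n$.

Finally suppose that $\mathbf H=\PGL_n$ but the image is not large. By Goursat's lemma, the projections of $\Gamma_{\tilde F}$ to two of the factors differ by an automorphism of $\PGL_n$. At a fixed completely split prime, two components of the Satake parameter then agree up to a scalar and possibly inversion.
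\end{proof}

\subsection{Description of cohomology}
Kottwitz's theorem \cite[Thm.~1]{Kot92} states the following for any $\xi$ and $\pi_f$. For almost all $\fq$, the $\pi_f$-multiplicity space in $\sum(-1)^iH^i_\xi$ equals $a(\pi_f)(r\circ\varphi_{\pi_q})|\cdot|^{-d/2}$ as a virtual representation of $W_{E_\fq}$. For $\xi=\xi_0$ and $a=|a(\pi_f)|$, it gives
\begin{equation}\label{eq:Kottwitz}
\det(X-\Frob_\fq\mid W_\pi)=\sH_{\Frob_\fq}(X)(\pi_q)^a\qquad\text{for almost all }\fq.
\end{equation}

\begin{prop}\label{prop:isotypic}
If $\pi$ has large image, then $W_\pi\cong R_\pi^{\oplus a}$ for an irreducible $N$-dimensional representation $R_\pi$ of $\Gamma_E$. For every CM type $\Psi$ we have $R_\pi|_{\Gamma_\Psi}\cong R_{\pi,\Psi}$.
\end{prop}
\begin{proof}
We write $V$ for $V\otimes\Ql$. We first restrict to $\Gamma_{\tilde F}$ and argue as in \cite{Nek18,FN19}. Let $\mathbf H$ be the Zariski closure of the image of $\Gamma_{\tilde F}$ in $\GL(W_\pi)$. By \eqref{eq:local} and \eqref{eq:Kottwitz}, the semisimplification of $W_\pi|_{\Gamma_{\tilde F}}$ is $R_{\pi,\Phi}^{\oplus a}$. So $\mathbf H=\mathbf U\rtimes\mathbf M$, where $\mathbf U$ is the unipotent radical and $\mathbf M$ is identified with the Zariski closure of $R_{\pi,\Phi}(\Gamma_{\tilde F})$. As the image is large,
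\[r(\hat G^{\mathrm{der}})\subset\mathbf M\subset r(\hat G),\]
and $W_\pi\cong V\otimes\Ql^a$ as a representation of $\mathbf M$.

The Eichler--Shimura relation $\sH_{\Frob_\fq}(\Frob_\fq)=0$ holds at almost all completely split primes \cite{Wed00}; it also follows from (B) and (C). By density, each $h\in\mathbf H$ is annihilated by its characteristic polynomial on $V$.

Conjugation by $\mathbf M$ on $\mathrm{Lie}\,\mathbf U\subset\End(W_\pi)$ comes from a representation of $\hat G^{\mathrm{ad}}$. Every nonzero such representation has the weight zero. So if $\mathbf U\ne1$, some $1\neq u\in\mathbf U$ commutes with a maximal torus of $\mathbf M$. Choose $t$ in that torus with $N$ distinct eigenvalues on $V$, which is possible since $r$ is minuscule. Then $tu$ is not semisimple, yet it is annihilated by a separable polynomial. This is absurd, so $\mathbf U=1$.

Now let $g\in\Gamma_E$. It normalizes the span $\End(V)\otimes1$ of $\mathbf M$, so it acts as $A\otimes B$. A power of $B$ is scalar. We show that $B$ itself is scalar. By \eqref{eq:Kottwitz} and density, the characteristic polynomial on $W_\pi$ of each element of $g\mathbf M$ is an $a$-th power. After multiplying $A$ by an element of $\mathbf M$, we may assume that it normalizes a Borel pair of $r(\hat G^{\mathrm{der}})$. It then commutes with the sum $\nu$ of the positive coroots. For general $t$, the operator $\nu(t)A\otimes B$ has disjoint spectra on the distinct $\nu$-weight spaces of $W_\pi$. The top weight space is the tensor product of the highest weight line with $\Ql^a$. All eigenvalues have multiplicity divisible by $a$, so $B$ has only one eigenvalue. Being semisimple, $B$ is scalar.

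Thus $W_\pi\cong R_\pi^{\oplus a}$, where $R_\pi$ is irreducible already on $\Gamma_{\tilde F}$. The last assertion follows from \eqref{eq:local}, \eqref{eq:Kottwitz} and the Chebotarev theorem.
\end{proof}

From now on we realize $R_\pi$ on $V\otimes\Ql$, so that it extends $R_{\pi,\Phi}$.

\section{Proof of the main results}\label{sec:proof}
\subsection{Determinants}\label{sec:det}
Let $\cX$ be the set of $\pi_f$ with large image that occur in $\cH(K')$ for some admissible $K'$. Let $\cB_0\subset\cB$ be the closed subring of elements that preserve all the summands $\pi_f^{K'}\otimes W_\pi$. Let $\cA\subset\cB_0$ be the closed subring of elements that, for each $\pi\in\cX$, act on these summands through an endomorphism of $R_\pi$. It contains the image of $\Gamma_E$, and the images of the Bernstein centers at primes outside $\cQ\cup\{\ell\}$. Let $\T_\infty\subset\cA$ be the closure of the image of $\T^{S\cup\cQ}$.

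\begin{prop}\label{prop:faithful}
Let $0\neq P_0\in\T^{S\cup\cQ}$. An element of $\cB_0$ is zero if it kills the $\pi$-summands for all $\pi\in\cX$ with $P_0(\pi)\ne0$. Consequently
\[\cA\to\prod_{\pi\in\cX}\End(R_\pi)\]
is a closed embedding for the product topology, and $\cA$ commutes with all Hecke operators at primes outside $\cQ\cup\{\ell\}$.
\end{prop}
\begin{proof}
Apply Theorem \ref{thm:density}, taking for $P$ the product of $P_0$ with the element of Lemma \ref{lem:large} for $\Sigma=S\cup Q$. The embedding is closed because $\cA$ is compact. For the last assertion, apply the first to a commutator.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Consider finitely many $\pi\in\cX$. For almost all $\fq$ not above $\cQ$, the characteristic polynomials of the $R_\pi(\Frob_\fq)$ are the values of $\sH_{\Frob_\fq}\in\T_\infty[X]$, by \eqref{eq:Kottwitz}. These Frobenius elements are dense in $\Gamma_E$. Since $\T_\infty$ is closed in $\prod_\cX\Ql$, the characteristic polynomial of $(R_\pi(g))_{\pi\in\cX}$ lies in $\T_\infty[X]$ for every $g\in\Gamma_E$. By \cite[Cor.~1.14]{Che14}, the determinants of the $R_\pi$ come from a continuous determinant $\sD_\infty$ over $\T_\infty$. Let $\sD$ be its base change along $\T_\infty\to\T$.

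The continuous map $\T_\infty\to\T/\ell^m$ factors through the projection to finitely many $\pi$. This gives (1) at primes not above $\cQ$. That property already determines $\sD$, by the Chebotarev theorem, so $\sD$ does not depend on $\cQ$.

Let $p\notin\cQ\cup\{\ell\}$, and let $\gamma\in W_{E_\fp}$ stabilize a CM type. The coefficients of $\sD_\infty(X-\gamma)$ and of $\sH_\gamma(X)$ lie in $\cA$. They agree at each $\pi\in\cX$, by \eqref{eq:local} and Proposition \ref{prop:isotypic}. So they are equal in $\cA$, which proves (2) for such $p$. Replacing $\cQ$ with a disjoint set gives (1) and (2) at the remaining primes.

The Cayley--Hamilton ideal of $\sD_\infty$ in $\T_\infty[\Gamma_E]$ acts by zero on each $R_\pi$. So it maps to zero in $\cA$. This ideal is generated by the polarizations of the Cayley--Hamilton identity, and its formation commutes with base change \cite[\S1]{Che14}. This proves (3).
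\end{proof}

The same argument glues the $\rho_\pi$, the $\Lambda^{a_\tau}\rho_\pi^\tau$ and the $\chi_\pi$ to determinants over $\T_\infty$. Their base changes to $\T$ are the objects $\sD_0$, $\Lambda^{a_\tau}\sD_0^\tau$ and $\chi$ of the introduction. They do not depend on $\cQ$. For $q\in\cQ$, using a disjoint set of auxiliary primes shows that the Hecke operators at $q$ act through polynomials in the values of $\sD_0$ and $\chi$. Hence $\T_\infty\to\T$ is surjective.

\begin{proof}[Proof of Corollary \ref{cor:main}]
In case (i), no orbit of $W_{E_\fp}$ on the embeddings of $F$ is stable under complex conjugation, so $W_{E_\fp}$ stabilizes a CM type. In case (ii), $\Gamma_E$ stabilizes the CM type $\{\tau:a_\tau<n/2\}$.

Let $\pi_f$ occur in some $H^i_\xi$. Choose $K$ with $\pi_f^K\ne0$, and let $\cV$ be a lattice in $\xi$. Specializing $\sD$ at $\pi_f$ gives a semisimple representation $R$ of $\Gamma_E$. Kottwitz's theorem, Theorem \ref{thm:main}(1) and the Chebotarev theorem show that the virtual multiplicity space of $\pi_f$ has the same trace as $a(\pi_f)R$ modulo every power of $\ell$. So it equals $a(\pi_f)R$. By Theorem \ref{thm:main}(2), the semisimplification of $R|_{W_{E_\fp}}$ is $(r\circ\varphi_{\pi_p})|\cdot|^{-d/2}$. This proves (1).

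For (2), filter $H^i(\Sh_K,\overline\bbF_\ell)_\fm$ by the powers of $\fm$. By Theorem \ref{thm:main}(3), the graded pieces are modules over the Cayley--Hamilton quotient of $\overline\bbF_\ell[\Gamma_E]$ for $\sD\bmod\fm$. The simple modules of this quotient are the constituents of $\bar R_\fm$ \cite[Lem.~2.8, Thm.~2.12]{Che14}.
\end{proof}

\subsection{Partial Galois actions}
For $\tau\in\Phi$, let $r_\tau:\GL_n\to\GL(V)$ be the action on the factor $\Lambda^{a_\tau}$. Let $dr_\tau:M_n\to\End(V)$ be its derivative.

\begin{prop}\label{prop:partial}
Let $j$ be $r_\tau$ or $dr_\tau$. For every $g\in\Gamma_{\tau F}$, the family $y_\pi=j(\rho_\pi^\tau(g))$, $\pi\in\cX$, belongs to $\cA$.
\end{prop}
\begin{proof}
Since $\cA$ is closed, we may assume that $g\in W_{\Q_q}$ is a Frobenius element at a prime $q\notin S\cup\cQ$, with $g\tau=\tau$. Let $k$ be the order of $g$ in $\mathrm{Gal}(\tilde F/\Q)$. For $s$ in the coset $\hat G\rtimes g$, let $s_\tau\in\GL_n$ be its $\tau$-component. Because $g$ fixes $\tau$, both of the maps
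\[y(s)=j(q^{(n-1)/2}s_\tau),\qquad f(s)=q^{kd/2}r(s^k)\]
from $\hat G\rtimes g$ to $\End(V)$ are $\hat G$-equivariant. Pull them back along $\varphi\mapsto\varphi(g)$, and apply (B) and (C) to the modules $\cO_m[K/K']$. By naturality we obtain elements $y$ and $f=g^k$ of $\cB$. They commute with $G(\Q_q)$ and with the Hecke correspondences away from $q$, so they lie in $\cB_0$. We must show that $y$ acts by $y_\pi$ for each $\pi\in\cX$.

Let $s=t\rtimes g$, with $t$ in the diagonal torus $\hat T$. On the weight space of $V$ of weight $\lambda$, the operator $f(s)$ acts by $q^{kd/2}\lambda'(t)$, where $\lambda'=\sum_{i=0}^{k-1}g^i\lambda$. The operator $y(s)$ acts by a scalar that depends only on $t$ and on the component $\lambda_\tau$. Since $\lambda'_\tau=k\lambda_\tau$, the character $\lambda'$ determines $\lambda_\tau$.

Let $A(X)=\prod(X-q^{kd/2}\lambda'(t))$, the product being over the distinct $\lambda'$, and let $P_0\neq0$ be its discriminant. Lagrange interpolation gives a unique polynomial $B$ with $\deg B<\deg A$ such that
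\begin{equation}\label{eq:interp}
A(f)=0,\qquad P_0\,y=B(f).
\end{equation}
The coefficients of $A$ and $B$ are regular functions on $\hat T\rtimes g$, invariant under its normalizer in $\hat G$. By the twisted Chevalley restriction theorem they are invariant functions on $\hat G\rtimes g$, that is, spherical Hecke operators at $q$. The conjugates of $\hat T\rtimes g$ are dense, so \eqref{eq:interp} holds on $\hat G\rtimes g$, and hence on each $\cH(K')$.

Let $\pi\in\cX$ satisfy $P_0(\pi)\neq0$. Then $R_\pi(g^k)$ is semisimple by \eqref{eq:interp}. So $\rho_\pi^{\tau'}(g^k)$ is semisimple for each $\tau'$ with $0<a_{\tau'}<n$, and the remaining tensor factors of $V$ are lines. By Proposition \ref{prop:galois}, the pair $(R_\pi(g^k),y_\pi)$ is therefore conjugate to $(f(s),y(s))$ for $s=\varphi_{\pi_q}(g)$. Hence $P_0(\pi)y_\pi=B(R_\pi(g^k))$. Comparing with \eqref{eq:interp} shows that $y$ acts by $y_\pi$.

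Now let $\pi_0\in\cX$ be arbitrary. Choose $g_1,\dots,g_{N^2}\in\Gamma_{\tilde F}$ whose images form a basis of $\End(R_{\pi_0})$. By the invariant theory of matrices, the functions $\pi\mapsto\tr R_\pi(g_ig_{i'})$ and $\pi\mapsto\tr(y_\pi R_\pi(g_i))$ are polynomials over $\Q$ in values of $\chi_\pi$ and of $\tr\rho_\pi$. So they lie in $\T_\infty[1/\ell]$. Cramer's rule gives $b,b_i\in\T_\infty$ with $b(\pi_0)\neq0$ and
\[b(\pi)y_\pi=\sum_ib_i(\pi)R_\pi(g_i)\qquad\text{for all }\pi\in\cX.\]
By the previous paragraph and Proposition \ref{prop:faithful}, $by=\sum b_ig_i$ in $\cB_0$. Hence $y$ acts on the $\pi_0$-summands by $y_{\pi_0}$.
\end{proof}

\subsection{Finishing the proof of Theorem \ref{thm:tensor}}
Let $\theta_\tau(g)\in\cA$ be the family $r_\tau(\rho_\pi^\tau(g))$. The continuity and all the identities asserted in (1) hold in $\prod_\cX\End(R_\pi)$. By Proposition \ref{prop:faithful} they hold in $\cA$, and so on $H^i(\Sh_K,\cV)$. The action of $\cA$ commutes with the Hecke operators away from $\ell$, by the same proposition and the surjectivity of $\T_\infty\to\T$. This proves (1).

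For (2), let $\T_{\infty,\fm}$ be the local factor of the profinite ring $\T_\infty$ corresponding to $\fm$. Let $\cA_\fm$ be the corresponding factor of $\cA$, and $\cX_\fm$ the corresponding subset of $\cX$. By \cite[Thm.~2.22]{Che14}, the $n$-dimensional determinant over $\T_{\infty,\fm}$ comes from a surjection
\[\rho_\infty:\T_{\infty,\fm}[\Gamma_F]\to M_n(\T_{\infty,\fm}).\]
For $\pi\in\cX_\fm$, choose the basis of $\rho_\pi$ so that it is the specialization of $\rho_\infty$. Then
\[\cA_\fm\subset\End_\cO(V)\otimes_\cO\prod_{\cX_\fm}\Ql.\]
The map $dr_\tau$ is linear and $\rho_\infty$ is surjective. So Proposition \ref{prop:partial} shows that $\cA_\fm$ contains $dr_\tau(M_n(\cO))$ for each $\tau$.

These elements generate $\End_\cO(V)$. Indeed, let $E_{ii'}$ be the matrix units. On $\Lambda^a\cO^n$, products of the $dr(E_{ii})$ give the projectors onto the standard basis vectors. Products of the $dr(E_{ii'})$ carry any basis vector to any other, up to sign. It follows that
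\[\cA_\fm=\End_\cO(V)\otimes_\cO\T^+_\infty,\]
where $\T^+_\infty$ is the centralizer of $\End_\cO(V)$ in $\cA_\fm$. This is a subring of $\prod_{\cX_\fm}\Ql$, so it is commutative, and it contains $\T_{\infty,\fm}$.

The map $\Gamma_E\to\cA_\fm^\times=\GL_N(\T^+_\infty)$ specializes to $R_\pi$ at each $\pi\in\cX_\fm$. So its determinant is $\sD_\infty$, and its restriction to $\Gamma_\Phi$ is $\chi\otimes\bigotimes_\tau\Lambda^{a_\tau}\rho_\infty^\tau$. Let $\T^+$ be the image of $\T^+_\infty$ in $\End_{D(\cO)}(R\Gamma(\Sh_K,\cV)_\fm)$, and let $R_\fm$ be the resulting representation. Morita equivalence gives
\[H^i(\Sh_K,\cV)_\fm\cong V\otimes_\cO M^i=R_\fm\otimes_{\T^+}M^i,\qquad M^i=\Hom_{\End(V)}\big(V,H^i(\Sh_K,\cV)_\fm\big).\]
The Hecke operators away from $\ell$ commute with $\End_\cO(V)$, so they act through $M^i$. If $\Gamma_\Phi=\Gamma_E$, then $R_\fm$ has entries in $\T_\fm$, and we may replace $\T^+$ by $\T_\fm$. \qed

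\end{document}
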